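# Positive solutions of superlinear elliptic equations without the Ambrosetti–Rabinowitz condition or any substitute

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $-\Delta_pu=f(u)$ has a positive solution in every bounded Lipschitz domain under growth assumptions alone: $f(t)/t^{p-1}$ is bounded and below the first eigenvalue near zero, above it near infinity, and $f$ is subcritical. The key is that the energy of a positive solution always controls its Sobolev norm. The method also removes the Ambrosetti–Rabinowitz condition for modified Schrödinger equations in $\mathbb R^N$ with regular confining potentials. Two examples mark its limits: existence can fail for general $f(x,u)$, and a priori bounds can fail for $f(u)$.

## 1. Introduction

Candela, Salvatore and Sportelli [CSS] found a nontrivial bounded solution of
$$-\operatorname{div}\big(A(x,u)|\nabla u|^{p-2}\nabla u\big)+\tfrac1pA_t(x,u)|\nabla u|^p+V(x)|u|^{p-2}u=g(x,u)\tag{1}$$
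in $\mathbb R^N$ for confining $V$. They assume the Ambrosetti–Rabinowitz condition [AR],
$$0<\mu G(x,t)\le t\,g(x,t),\qquad \mu>p,\quad G=\textstyle\int_0^tg,\tag{AR}$$
together with matching inequalities between $A$ and $tA_t$. These conditions make the energy control the norm.

Whether superlinear and subcritical growth alone give a positive solution is a question going back to de Figueiredo, Lions and Nussbaum [FLN] and Lions [L]. To our knowledge it has remained open even for
$$-\Delta_pu=f(x,u),\quad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\tag{2}$$
with $p=2$, $f=f(u)$ and $\Omega$ a general smooth bounded domain. The best previous results are of four kinds.

* (AR) is replaced by another structural condition, typically on $tf-pF$, where $F=\int_0^tf$. See [CM, J, MS], and [CFM] for coefficients depending on $u$.
* With no structural condition, the problem with $\lambda f$ is solvable for *almost every* $\lambda$. This uses Struwe's monotonicity trick [St, J, SZ].
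* Moving planes and the Pohozaev identity give existence in smooth convex domains, or under further global conditions on $f$ [FLN, L]. For $p\ne2$, [DP] assumes both strict convexity and conditions on $f$.
* A priori bounds hold for $p=2$ if the growth exponent is below $(N+1)/(N-1)$ [BT, Si]. Blow-up methods apply if $f$ is asymptotically a power or regularly varying [GS, QS].

### Results

Let $N\ge2$ and $1<p<\infty$. Put $p^*=Np/(N-p)$ if $p<N$; otherwise let $p^*$ be any fixed number larger than $p$. Let $\Omega$ be a bounded Lipschitz domain and $\lambda_1$ the first Dirichlet eigenvalue of $-\Delta_p$. Let $f:\Omega\times[0,\infty)\to\mathbb R$ be measurable in $x$ and continuous in $t$, and set
$$J(u)=\int_\Omega\Big(\tfrac1p|\nabla u|^p-F(x,u)\Big).$$
In the following hypotheses, limits are uniform in $x$.

**(F1)** For each $M$, $|f(x,t)|\le C_Mt^{p-1}$ on $[0,M]$, and $\liminf_{t\to\infty}f/t^{p-1}>\lambda_1$.

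**(F2)** For each $\varepsilon>0$ there are $\delta,C_\varepsilon>0$ such that, for $|x-y|\le\delta$ and $t\geq 0$,
$$|f(y,t)-f(x,t)|\le\varepsilon|f(x,t)|+C_\varepsilon t^{p-1}.$$

**(F3)** $\limsup_{t\to0}f/t^{p-1}<\lambda_1$ and $\lim_{t\to\infty}f/t^{p^*-1}=0$.

Condition (F2) is automatic if $f=f(t)$. It also holds for $k(x)f_0(t)-V(x)t^{p-1}$ with $0<k\in C(\overline\Omega)$ and $V\in L^\infty$.

**Theorem 1 (energy controls the norm).** *Assume (F1) and (F2). There is $C$ such that every nonnegative $u\in W_0^{1,p}(\Omega)\cap L^\infty(\Omega)$ with $f(x,u)\le-\Delta_pu\le2|f(x,u)|$ satisfies*
$$\int_\Omega|\nabla u|^p\le C\,(1+|J(u)|).$$

No upper bound on the growth of $f$ at infinity is needed here.

**Theorem 2 (existence).** *Under (F1)–(F3), problem (2) has a bounded positive solution.*

For example, with $p=2$ this covers $f(t)=t^q(\delta+\sin^2t)$ for every $\delta>0$ and every subcritical $q>1$. For small $\delta$, the quantity $tf-2F$ takes both positive and negative values of order $t^{q+1}$.

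**Theorem 3 (modified Schrödinger equations).** *Let $A=A(t)\in C^1([0,\infty))$ with $\inf A>0$, and put $H(t)=\int_0^tA^{1/p}$. Let $g=g(t)$ be continuous, with $g=o(t^{p-1})$ at $0$ and $g=o(H'H^{p^*-1})$ at infinity.*

*(a) If $0\le V\in L^\infty(\Omega)$ and $g/(H'H^{p-1})\to\infty$ at infinity, then (1) has a bounded positive solution in $W_0^{1,p}(\Omega)$.*

*(b) Suppose that $g\ge0$ and $G/H^p\to\infty$ at infinity. Let $0<V\in C^1(\mathbb R^N)$ satisfy, for some $\Lambda,\kappa>0$,*
$$|\nabla V|\le\Lambda V\ \text{ in }\mathbb R^N,\qquad x\cdot\nabla V\ge\kappa V\ \text{ for large }|x|.$$
*Then (1) has a positive solution $u\in W^{1,p}(\mathbb R^N)\cap L^\infty(\mathbb R^N)$ with $\int Vu^p<\infty$.*

Thus, for $N\ge3$, the equation $-\Delta u-u\Delta(u^2)+(1+|x|^2)u=g(u)$ has a positive solution whenever $g\geq0$ is continuous, $g=o(t)$ at $0$, and $G/t^4\to\infty$, $g=o(t^{(3N+2)/(N-2)})$ at infinity.

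Compared with [CSS], part (b) drops (AR) and both conditions on $tA_t$, and allows the full subcritical range determined by $A$. It does not contain their theorem: here $A$ and $g$ do not depend on $x$, and the assumptions on $V$ are stronger.

**Theorem 4 (counterexamples).** *Let $p=2$, $N\ge3$, $\frac N{N-2}<q<\frac{N+2}{N-2}$, and let $\Omega$ be the unit ball. There are nonlinearities with $c\,t^q\le f\le Ct^q$, $c>0$, of each of the following kinds.*

*(a) $f=f(x,t)$ is $C^1$ and (2) has no solution.*

*(b) $f=f(t)$ is locally Lipschitz and the solutions of (2) form an unbounded set in $L^\infty$.*

By (a), condition (F2) cannot be dropped from Theorem 2, and the exceptional set of parameters in the monotonicity trick can be nonempty. By (b), Theorem 2 cannot be obtained from an a priori bound on all solutions, even in a ball. We make no claim about sign-changing solutions.

### Method and standard facts

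We replace $u$ by its minimum over a growing cone. That this *erosion* preserves supersolutions is familiar from inf-convolutions. The new point is that it lowers the energy by a definite multiple of the gradient energy it destroys. The flow by parallel sets in the Heintze–Karcher inequality suggested this estimate.

Write $a(\xi)=|\xi|^{p-2}\xi$. We use the following standard facts.

**(S1)** If $0\le u\in W_0^{1,p}$ and $-\Delta_pu\le C(u^{p-1}+u^{p^*-1})$ in $\Omega$ or in $\mathbb R^N$, then $u$ is bounded. In $\mathbb R^N$ it tends to zero at infinity [Se, GV].

**(S2)** If $\Delta_pu\in L^\infty_{loc}$, then $u\in C^1$ [D]. If $u\in W_0^{1,p}(\Omega)$ and $\Delta_pu\in L^\infty(\Omega)$, its extension by zero is continuous [LU].

**(S3)** There is $\sigma>0$ such that nonnegative solutions of $-\Delta_pu\ge-C_0u^{p-1}$ in a domain satisfy $\|u\|_{L^\sigma(Z)}\le C_Z\inf_Zu$ on compact subsets $Z$ [T]. In particular, $u>0$ or $u\equiv0$.

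**(S4)** If $w_k\rightharpoonup w$ in $W^{1,p}_{loc}$ and $\limsup\int\psi\,a(\nabla w_k)\cdot\nabla(w_k-w)\le0$ for all $0\le\psi\in C_c^\infty$, then $w_k\to w$ in $W^{1,p}_{loc}$.

## 2. The erosion inequality

Set
$$D(\xi,\xi')=\tfrac1p|\xi|^p-\tfrac1p|\xi'|^p-a(\xi')\cdot(\xi-\xi')\ge0.$$
This function is $p$-homogeneous and positive off the diagonal. For $|\xi|=1$ it tends to infinity with $|\xi'|$. Hence, for each $\gamma>0$, there is $c_\gamma>0$ such that
$$D(\xi,\xi')\ge c_\gamma|\xi|^p\qquad\text{if }|\xi-\xi'|\ge\gamma|\xi|.\tag{3}$$

We treat two cases together. In the first, $\Omega$ is bounded, $B$ is an open ball, and a *cutoff* is a nonnegative function in $C_c^\infty(B)$. In the second, $\Omega=B=\mathbb R^N$ and the only cutoff is the constant $1$. Put $U=\Omega\cap B$; integrals in this section are over $U$. We assume the following.

* $0\le u\in W_0^{1,p}(\Omega)\cap C^1(\Omega)$, and its extension by zero is bounded and uniformly continuous.
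* $T$ is compact and convex, $0\in T\subset\overline B_1$, $r>0$, and $U+rT\subset\Omega$.
* $b$ is a Carathéodory function with $|b(x,t)|\le m(x)t^{p-1}$ for $0\le t\le\sup u$, where $m$ is locally bounded and $\int mu^p<\infty$.
* For every $z\in rT$, the translate $w=u(\cdot+z)$ is a *supersolution*, meaning $-\Delta_pw\ge b(x,w)$ in $U$.

Define
$$S_su(x)=\min_{z\in T}u(x+sz),\qquad0\le s\le r.$$
Then $S_0u=u$, and $S_su$ is nonincreasing in $s$.

**Lemma 5.**

*(a) $S_su(x)$ is locally Lipschitz on $U\times[0,r]$, and $0\le-\partial_sS_su\le|\nabla S_su|$ a.e.*

*(b) Each $S_su$ is a supersolution.*

*(c) Suppose $b\ge-m_0(x)t^{p-1}$ with $m_0\ge0$ and $\int m_0u^p<\infty$. For every cutoff $\zeta$, we have $\zeta S_su\in W_0^{1,p}(U)$ and*
$$\int\zeta^p|\nabla S_su|^p\le C_p\int\Big(\zeta^p|\nabla u|^p+(|\nabla\zeta|^p+m_0\zeta^p)u^p\Big).$$

*Proof.* (a) For a closed ball $Z\subset U$, the function $u$ is Lipschitz on $Z+rT$. This gives the first claim. Convexity of $T$ gives $S_{s+h}=S_hS_s$. So, at points of differentiability,
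$$0\le S_su-S_{s+h}u\le h|\nabla S_su|+o(h).$$

(b) The minimum of two supersolutions $w,w'$ is a supersolution. Indeed, let $0\le\psi\in C_c^\infty(U)$ and $\theta=\min\{1,(w'-w)_+/\delta\}$. Test the two inequalities with $\psi\theta$ and $\psi(1-\theta)$, and add. The term containing $\nabla\theta$ is nonpositive because $a$ is monotone. Discard it and let $\delta\to0$.

Now take a dense sequence $(z_i)$ in $sT$ with $z_1=0$. The supersolutions $w_k=\min_{i\le k}u(\cdot+z_i)$ are locally equi-Lipschitz and converge uniformly to $S_su$. Testing with
$$\psi\,\big(S_su-w_k+\|w_k-S_su\|_\infty\big)\geq0$$
verifies the hypothesis of (S4). We can therefore pass to the limit in the inequality.

(c) We have $w_k\in W^{1,p}(\mathbb R^N)$ and $0\le w_k\le u$, so $w_k\in W_0^{1,p}(\Omega)$. By density and dominated convergence, $\zeta^p(u-w_k)$ is an admissible test function. It gives
$$\int\zeta^p|\nabla w_k|^p\le\int(\zeta|\nabla w_k|)^{p-1}\big(\zeta|\nabla u|+p|\nabla\zeta|u\big)+\int m_0\zeta^pu^p.$$
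Apply Young's inequality and pass to the weak limit. ∎

For $|e|=1$ and $0<\gamma\le\frac12$, let
$$T(e,\gamma)=\{t\omega:\ 0\le t\le1,\ |\omega|=1,\ |\omega-e|\le\gamma\}.$$
This set is convex, and $\overline B_\beta\subset T(e,\gamma)-e/2\subset\overline B_1$ for some $\beta=\beta(\gamma)>0$.

**Proposition 6.** *For a cutoff $\eta$, put*
$$E(w)=\int\eta\Big(\tfrac1p|\nabla w|^p-\int_0^wb(x,t)\,dt\Big),\qquad L=\|\nabla\eta\|_\infty\sup_{s\le r}\int_{\operatorname{supp}\eta}|\nabla S_su|^p.$$

*(i) If $\phi\in W^{1,p}(\mathbb R^N)$ and $S_ru\le\phi\le u$, then $E(S_ru)\le E(\phi)+rL$.*

*(ii) If $T=T(e,\gamma)$, then*
$$c_\gamma\int_{\{S_ru<u,\ \partial_eu\ge2\gamma|\nabla u|\}}\eta|\nabla u|^p\ \le\ E(u)-E(S_ru)+rL.$$

*Proof.* Fix an integer $k$. Set $s_j=jr/k$, $w_j=\min(\phi,S_{s_j}u)$ and $d_j=w_j-w_{j+1}\ge0$. Then $w_0=\phi$ and $w_k=S_ru$.

Where $d_j>0$ we have $w_{j+1}=S_{s_{j+1}}u$, and $\nabla d_j=0$ a.e. elsewhere. Testing the inequality for $S_{s_{j+1}}u$ with $\eta d_j$ therefore gives
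$$\int\eta\,a(\nabla w_{j+1})\cdot\nabla d_j\ge\int\eta\,b(x,w_{j+1})d_j-\int|\nabla\eta|\,|\nabla S_{s_{j+1}}u|^{p-1}d_j.$$
By the definition of $D$,
$$\begin{aligned}E(w_j)-E(w_{j+1})\ge{}&\int\eta D(\nabla w_j,\nabla w_{j+1})-\int|\nabla\eta|\,|\nabla S_{s_{j+1}}u|^{p-1}d_j\\&-\int\eta\int_{w_{j+1}}^{w_j}|b(x,t)-b(x,w_{j+1})|\,dt.\end{aligned}$$

Lemma 5(a) gives $d_j\le\int_{s_j}^{s_{j+1}}|\nabla S_su|\,ds$. By Hölder's inequality, the second integrals sum to at most $rL$.

The third integrals sum to at most $\int\eta\,\omega_k(x)u$. Here $\omega_k(x)$ is the modulus of continuity of $b(x,\cdot)$ on $[0,u(x)]$, evaluated at $\max_j\|d_j\|_\infty$. Uniform continuity of $u$ gives $\omega_k\to0$ a.e., and $\omega_k\le2mu^{p-1}$. Dominated convergence yields
$$\sum_j\int\eta D(\nabla w_j,\nabla w_{j+1})\le E(\phi)-E(S_ru)+rL+o(1)\qquad(k\to\infty).\tag{4}$$
This proves (i).

For (ii), take $\phi=u$, so that $w_j=S_{s_j}u$. Let $x$ lie in the set of integration, and suppose all $w_j$ are differentiable at $x$. There is $j$ with
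$$u(x)=w_j(x)>w_{j+1}(x).$$
Since $w_j\le u$, we have $\nabla w_j(x)=\nabla u(x)$. Also, $w_{j+1}(x)=u(x+t\omega)$ for some $0<t\le s_{j+1}$ and some unit vector $\omega$ with $|\omega-e|\le\gamma$.

For $0\le\tau\le t$, the point $x+t\omega$ belongs to $x+\tau\omega+s_{j+1}T$. Hence $w_{j+1}(x+\tau\omega)\le w_{j+1}(x)$. It follows that
$$\nabla w_{j+1}(x)\cdot\omega\le0,\qquad\text{whereas}\qquad\nabla w_j(x)\cdot\omega\ge\gamma|\nabla u(x)|.$$
By (3), $D(\nabla w_j,\nabla w_{j+1})\ge c_\gamma|\nabla u|^p$ at $x$. Insert this in (4) and let $k\to\infty$. ∎

## 3. Proof of Theorem 1

Suppose there are admissible functions $u_n$ with
$$K_n:=\int|\nabla u_n|^p\ge n(1+|J(u_n)|).$$
Put $v_n=K_n^{-1/p}u_n$. We write $u,K$ for $u_n,K_n$. The symbol $o(K)$ refers to $n\to\infty$ with all other parameters fixed. By (F1), $f\ge-C_0t^{p-1}$. By (S2), $u$ has the regularity required in Section 2.

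**Step 1: lower-order terms are negligible.** Choose $\lambda>\lambda_1$ and $t_0>0$ with $f\ge\lambda t^{p-1}$ for $t\ge t_0$. Choose $\psi\in C_c^\infty(\Omega)$ with $\int|\nabla\psi|^p<\lambda\int|\psi|^p$.

If $u>t_0$ on $\operatorname{supp}\psi$, testing with $|\psi|^p/u^{p-1}$ and using Young's inequality would give $\lambda\int|\psi|^p\le\int|\nabla\psi|^p$. So $\min_{\operatorname{supp}\psi}u\le t_0$, and (S3) gives
$$\int_Zu_n^\sigma\le C_Z\qquad\text{for every compact }Z\subset\Omega.\tag{5}$$
Thus $v_n\to0$ in measure. By Rellich's theorem, $v_n\to0$ in $L^p$, that is, $\int u^p=o(K)$.

**Step 2: bounded levels are negligible.** For $0<M<M'$, test $-\Delta_pu\le2|f|$ with
$$\min(u,M)-\frac M{M'}\min(u,M').$$
This function takes values in $[0,M]$ and vanishes where $u\ge M'$. Hence $\int_{\{u\le M\}}|\nabla u|^p\le(M/M')K+C(M,M')$. Since $M'$ is arbitrary,
$$\int_{\{u\le M\}}|\nabla u|^p=o(K)\qquad\text{for every }M.\tag{6}$$

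**Step 3: inward derivatives have negligible positive part.** Since $\Omega$ is Lipschitz, there are $d>0$, finitely many open balls $B^i$ of diameter at most $d$ covering $\overline\Omega$, and nonempty open sets $\Sigma_i\subset\mathbb S^{N-1}$ such that
$$x+t\omega\in\Omega\qquad\text{for }x\in\overline\Omega\cap B^i,\ \omega\in\Sigma_i,\ 0<t\le2d.\tag{7}$$
Take $\eta_i\in C_c^\infty(B^i)$ with $0\le\eta_i\le1$ and $\sum\eta_i=1$ on $\overline\Omega$. We claim that
$$\int\eta_i(\partial_ev_n)_+^p\to0\qquad\text{for every }i\text{ and every }e\in\Sigma_i.\tag{8}$$

Choose any $e_i\in\Sigma_i$. Take $\gamma$ so small that all unit vectors within $\gamma$ of $e_i$ lie in $\Sigma_i$. Fix $0<\varepsilon<1$, take $\delta,C_\varepsilon$ from (F2), and let $r\le\min(d,\delta)$. Section 2 applies in $\Omega\cap B^i$ with
$$T=T(e_i,\gamma),\qquad b=f-\varepsilon|f|-C_\varepsilon t^{p-1},\qquad m_0=2C_0+C_\varepsilon.$$
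Denote the corresponding objects by $S^i_s,E_i,L_i$. We estimate the three terms on the right of Proposition 6(ii).

First, $|f|\le f+2C_0t^{p-1}$ and $\int F(x,u)=K/p+o(K)$. With Step 1, this gives
$$\sum_iE_i(u)=J(u)+\varepsilon\int\!\!\int_0^u|f|+\frac{C_\varepsilon}p\int u^p\le\varepsilon K+o(K).$$

Second, for $x\in\Omega\cap B^i$, the set $x+rT\subset\Omega$ contains a ball of radius $\beta r$. The concentric ball of half that radius lies in a fixed compact subset of $\Omega$. By (5), $S_r^iu\le M$ on $\Omega\cap B^i$, with $M$ independent of $n$. Thus $E_i(S_r^iu)$ is bounded below independently of $n$. Moreover, $u\le M$ where $S^i_ru=u$, so (6) applies to that set.

Third, Lemma 5(c), with $\zeta=1$ on $\operatorname{supp}\eta_i$, gives $\sum L_i\le C_1K+o(K)$. The constant $C_1$ does not depend on $\varepsilon$, $r$ or $\gamma$.

Summing Proposition 6(ii) over $i$ and dividing by $K$, we obtain
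$$\limsup_{n\to\infty}\ c_\gamma\sum_i\int_{\{\partial_{e_i}v_n\ge2\gamma|\nabla v_n|\}}\eta_i|\nabla v_n|^p\le\varepsilon+C_1r.$$
The left side does not depend on $\varepsilon$ or $r$, so it is zero. Hence $\limsup\int\eta_i(\partial_{e_i}v_n)_+^p\le(2\gamma)^p$. Letting $\gamma\to0$ proves (8).

**Step 4: a small majorant.** We use Calderón's cone representation. Fix $i$ and put $w=\eta_iv_n$. Choose $0\le\theta\in C_c^\infty(\Sigma_i)$ with integral $1$, and set
$$\Psi_n=\max_{\omega\in\operatorname{supp}\theta}(\partial_\omega w)_+.$$
By (8) and Step 1, $(\partial_\omega w)_+\to0$ in $L^p$ for each $\omega\in\Sigma_i$. Since $\nabla w$ is bounded in $L^p$, approximating $\operatorname{supp}\theta$ by finite sets shows that $\Psi_n\to0$ in $L^p$.

Take a smooth $\chi\ge0$ with $\chi=1$ on $[0,d]$ and $\chi=0$ on $[2d,\infty)$. Put
$$\Gamma(y)=|y|^{1-N}\theta(y/|y|)\chi(|y|).$$
For a.e. $x\in B^i$ and a.e. $\omega$, we have $w(x)=\int_0^d\partial_\omega w(x-t\omega)\,dt$. Averaging against $\theta$ gives $w\le\Gamma*\Psi_n$. This inequality is trivial outside $B^i$.

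By the Calderón–Zygmund theorem, convolution with $\Gamma$ is bounded from $L^p(\mathbb R^N)$ to $W^{1,p}(\mathbb R^N)$. By (7), $\Gamma*\Psi_n$ vanishes a.e. outside $\Omega$. Since $\Omega$ is Lipschitz, it belongs to $W_0^{1,p}(\Omega)$.

Summing over $i$ gives functions $\phi_n\ge v_n$ with $\phi_n\to0$ in $W_0^{1,p}(\Omega)$. Test $-\Delta_pv_n\ge-C_0v_n^{p-1}$ with $\phi_n-v_n$:
$$1=\int|\nabla v_n|^p\le\|\nabla\phi_n\|_p+C_0\|v_n\|_p^{p-1}\|\phi_n\|_p\to0.$$
This contradiction proves Theorem 1. ∎

## 4. Proof of Theorem 2

We need a quantitative form of the Struwe–Jeanjean argument [St, J].

**Lemma 7.** *Let $I,P$ be $C^1$ functionals on a Banach space, with $P\ge0$, $I(0)=P(0)=0$ and $I(\bar u)<0$. Assume that the sets $\{I\le M,\ P\le M\}$ are bounded. Put $I_\varepsilon=I-\varepsilon P$ and $c_0=\max_{0\le t\le1}I(t\bar u)$. Let $c(\varepsilon)$ be the mountain pass level of $I_\varepsilon$ for paths from $0$ to $\bar u$.*

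*Suppose that, for $0<\varepsilon\le\varepsilon_0\le1$, we have $c(\varepsilon)>0$ and bounded Palais–Smale sequences of $I_\varepsilon$ have convergent subsequences. Then for each $0<\tau\le\varepsilon_0/2$ there are $\varepsilon\in(\tau,2\tau)$ and a critical point $u$ of $I_\varepsilon$ with*
$$0<I_\varepsilon(u)\le c_0,\qquad\varepsilon P(u)\le2c_0+2.$$

*Proof.* The function $c(\cdot)$ is nonincreasing with values in $(0,c_0]$. So there is $\varepsilon\in(\tau,2\tau)$ at which it is differentiable and $|c'(\varepsilon)|\le c_0/\tau$. Write $c=c(\varepsilon)$ and $M=|c'(\varepsilon)|+2$. Then $\varepsilon M\le2c_0+2$.

For small $h>0$, there is a path on which
$$I_\varepsilon\le I_{\varepsilon-h}\le c+(M-1)h.$$
At points of this path where $I_\varepsilon\ge c-h$, we have $P=(I_{\varepsilon-h}-I_\varepsilon)/h\le M$. These points lie in the closed bounded set $Y=\{P\le M,\ I_\varepsilon\le c+1\}$.

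Suppose $Y$ contains no critical point at level $c$. By compactness, $\|I_\varepsilon'\|$ is bounded away from zero at points close to $Y$ with energy close to $c$. The deformation lemma [W, Lemma 2.3] then gives $\delta>0$ and a continuous map which fixes $0$ and $\bar u$, does not increase $I_\varepsilon$, and sends $Y\cap\{I_\varepsilon\le c+\delta\}$ into $\{I_\varepsilon\le c-\delta\}$. For small $h$, it sends our path strictly below level $c$, a contradiction. ∎

Extend $f$ by zero for $t<0$. On $W_0^{1,p}(\Omega)$, take $I=J$ and $P(u)=\int\int_0^uf_+$. We check the hypotheses of Lemma 7.

Since $\int F\le P$, the required sets are bounded. By (F1), a large multiple of the first eigenfunction serves as $\bar u$. By (F3), for all small $\varepsilon\geq0$,
$$(f+\varepsilon f_+)\,t\le\lambda t^p+Ct^{p^*}\qquad(t\geq0),\quad\text{with }\lambda<\lambda_1.\tag{9}$$
This gives $c(\varepsilon)>0$. Because $f=o(t^{p^*-1})$, the nonlinear term is compact, so bounded Palais–Smale sequences have convergent subsequences.

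Lemma 7 gives $\varepsilon_n\to0$ and nonzero solutions of
$$-\Delta_pu_n=f(x,u_n)+\varepsilon_nf_+(x,u_n),\qquad0<J(u_n)\le3c_0+2.$$
Testing with the negative part shows $u_n\geq0$, and $u_n\in L^\infty$ by (S1). By Theorem 1, $(u_n)$ is bounded in $W_0^{1,p}$.

It is therefore a bounded Palais–Smale sequence for $J$, and a subsequence converges strongly to a solution $u\ge0$. Testing with $u_n$ and using (9) bounds $\|\nabla u_n\|_p$ away from zero, so $u\ne0$. By (S1) and (S3), $u$ is bounded and positive. ∎

## 5. Proof of Theorem 3

We use the change of variable $v=H(u)$ of [LWW, CJ]. In this section put
$$h=H^{-1},\qquad W=h^p/p,\qquad F=G\circ h,\qquad f=F'.$$
For bounded nonnegative $C^1$ functions, multiplying test functions by $A(u)^{1/p}$ shows that (1) is equivalent to the case $\varepsilon=0$ of
$$-\Delta_pv+VW'(v)=(1+\varepsilon)f(v).\tag{10}$$
We have $0\le W'(t)\le Ct^{p-1}$ for all $t\geq0$, and $W'(t)\ge c_Mt^{p-1}$ on $[0,M]$. Also, $f=o(t^{p-1})$ at $0$ and $f=o(t^{p^*-1})$ at infinity.

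In case (a), $f(t)-V(x)W'(t)$ satisfies (F1)–(F3), and Theorem 2 applies.

In case (b), we have $f\ge0$, $F/t^p\to\infty$ and $V(x)\to\infty$. Put
$$Q(v)=\int\Big(\tfrac1p|\nabla v|^p+VW(v)\Big),\qquad P(v)=\int F(v),\qquad I=Q-P.$$
By a solution we mean a nonnegative weak solution in $W^{1,p}$ with $Q(v)<\infty$. By (S1) and (S2), a solution in $\mathbb R^N$ is bounded, is $C^1$, and tends to zero at infinity. It is thus uniformly continuous, and $\int Vv^p<\infty$. It suffices to find a nonzero solution with $\varepsilon=0$.

Since $W(t)\ge c\min(t,1)^p$, for every $R\geq0$ we have
$$\int_{|x|>R}\min(v,1)^p\le\frac{C\,Q(v)}{\inf_{|x|>R}V}.\tag{11}$$

**Step 1: compactness.** *Let $v_j$ be nonzero solutions of (10) with parameters $\varepsilon_j\to\varepsilon$ in $[0,1]$, either in $\mathbb R^N$ or in $B_j$ with zero boundary values. If $Q(v_j)$ is bounded, a subsequence converges weakly to a nonzero solution $v$ in $\mathbb R^N$. Moreover, $P(v_j)\to P(v)$ and $Q(v)\le\liminf Q(v_j)$.*

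Choose $0<\delta\le1$ with $2f\le(\min V)W'$ on $[0,2\delta]$, and put $z_j=(v_j-\delta)_+$. By (11), the sets $\{z_j>0\}$ have bounded measure, and their measure outside $B_R$ tends to zero uniformly as $R\to\infty$. In particular, $\|z_j\|_{p^*}\le C\|\nabla z_j\|_p$. Together with (11), this shows that $(v_j)$ is bounded in $W^{1,p}\cap L^{p^*}$ and precompact in $L^p$.

Pass to a subsequence converging in $L^p$ and a.e. For every $\theta>0$ we have $tf(t)+F(t)\le\theta t^{p^*}+C_\theta t^p$. Hence $F(v_j)$ and $v_jf(v_j)$ converge in $L^1$. Testing with $\psi(v_j-v)$ and using (S4) shows that $v$ solves (10). The inequality for $Q$ is lower semicontinuity.

If $z_j=0$, testing with $v_j$ gives $v_j=0$. So $z_j\ne0$, and testing with $z_j$ gives
$$\|\nabla z_j\|_p^p\le2\int_{\{v_j>2\delta\}}f(v_j)z_j\le C\int z_j^{p^*}\le C\|\nabla z_j\|_p^{p^*}.$$
Thus $\int v_jf(v_j)\ge c>0$, and $v\ne0$.

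**Step 2: approximate solutions.** Extend $F$ and $W$ by zero for $t<0$. Choose $0\le\bar u\in C_c^\infty(B_1)$ with $I(\bar u)<0$. As in Section 4, Lemma 7 applies on $W_0^{1,p}(B_j)$, with $\varepsilon_0=1$ and $c_0$ independent of $j$.

For fixed $\tau=1/n$, it bounds $P$, and hence $Q$, independently of $j$. Letting $j\to\infty$, we obtain nonzero solutions $v_n$ in $\mathbb R^N$ with parameters $\varepsilon_n\in[1/n,2/n]$ and
$$I(v_n)\le C,\qquad\varepsilon_nP(v_n)\le C.\tag{12}$$

**Step 3: we may assume that**
$$I(\phi)\ge0\qquad\text{whenever }\phi\in W^{1,p},\ 0\le\phi\le v_n.\tag{13}$$

Suppose this fails for some $v=v_n$. On this order interval, the lower-order integrands are dominated by $CVv^p\in L^1$. So $I$ has a minimizer $\phi\ne0$ there.

Let $\widetilde I$ be the functional obtained by evaluating $f-VW'$ at $\min(t_+,v(x))$ instead of $t$. For $\xi\in\phi+C_c^\infty$, convexity and (10) give
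$$\widetilde I(\xi)-I(\min(\xi_+,v))\ge\varepsilon_n\int f(v)(\xi-v)_+\ge0.$$
Thus $\phi$ minimizes $\widetilde I$ under all such perturbations. It solves (10) with $\varepsilon=0$, and the theorem follows.

Assume (13) from now on. If $Q(v_n)$ has a bounded subsequence, Step 1 finishes the proof. Suppose instead that $Q(v_n)\to\infty$. Write $v=v_n$, $Q=Q(v)$ and $K=\int|\nabla v|^p$.

**Step 4: $Q\le C_2K$.** By (13), $\int F(v)\le Q$. Splitting the integral at a large level of $v$, and using $F/t^p\to\infty$ above it and (11) below it, we get
$$\int v^p=o(Q).\tag{14}$$

Let $\mathcal L=\frac1p|\nabla v|^p+VW(v)-(1+\varepsilon_n)F(v)$, which is integrable. The Pohozaev identity for $C^1$ solutions [DMS] states that, for $X\in C_c^1(\mathbb R^N;\mathbb R^N)$,
$$\int\Big(\mathcal L\operatorname{div}X-a(\nabla v)\cdot DX\,\nabla v+(X\cdot\nabla V)W(v)\Big)=0.$$
Take $X=\chi(|x|/R)x$, where $\chi$ is a nonincreasing cutoff equal to $1$ near $0$, and let $R\to\infty$. Monotone convergence applies to the last term outside a fixed ball. Using (12) and (13), we obtain
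$$\int(x\cdot\nabla V)W(v)=K-N\big(I(v)-\varepsilon_nP(v)\big)\le K+C.$$
Hence $\kappa\int VW(v)\le K+C+C\int v^p$. By (14), $Q\le C_2K$ for large $n$.

**Step 5: $K=o(Q)$.** Fix $r>0$ with $\mu:=\exp(\Lambda r)\le2$. Then $V(x+z)\le\mu V(x)$ for $|z|\le r$. So Section 2 applies in $\mathbb R^N$, with $L=0$, to both
$$b_1=f-\mu VW'\qquad\text{and}\qquad b_2=-2VW'.$$

Take $T=T(e,\gamma)$ with $\gamma=1/(2\sqrt N)$. For $b_1$, the energy is $E=I+(\mu-1)\int VW$, and $E(S_rv)\ge0$ by (13). Proposition 6(ii) gives
$$c_\gamma\int_{\{S_rv<v,\ \partial_ev\ge2\gamma|\nabla v|\}}|\nabla v|^p\le C+(\mu-1)Q.\tag{15}$$

It remains to treat the set $\{S_rv=v\}$. Let $S'_s$ denote erosion by $T'=T-e/2$, so that $S'_sv$ is a translate of $S_sv$. Fix an integer $\ell$, and put $\tau=r/(2\ell)$ and $y_k=S'_{k\tau}v$. Let $\phi_k$ be the mollification of $y_{2k+1}$ at radius $\beta\tau$, for $0\leq k<\ell$. Since $\overline B_\beta\subset T'$,
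$$y_{2k+2}\le\phi_k\le y_{2k},\qquad\int|\nabla\phi_k|^p\le C(r,\ell)\int v^p.$$
Apply Proposition 6(i) with $T'$ and $b_2$, replacing $r$ by $(2k+2)\tau$. It gives
$$\int|\nabla y_{2k+2}|^p\le C(r,\ell)\int v^p+2p\int V\big(W(y_{2k})-W(y_{2k+2})\big).$$

On $\{S_rv=v\}$ we have $S_sv=v$ for all $s\le r$. So the left side is at least $\int_{\{S_rv=v\}}|\nabla v|^p$. Averaging over $k$ makes the last term telescope:
$$\int_{\{S_rv=v\}}|\nabla v|^p\le C(r,\ell)\int v^p+\frac{2p}\ell\,Q.$$
Since $\ell$ is arbitrary, (14) shows that the left side is $o(Q)$.

At every point, $\partial_ev\ge2\gamma|\nabla v|$ for one of the $2N$ signed coordinate vectors $e$. Summing (15) over these vectors gives
$$K\le\frac{2N}{c_\gamma}(\mu-1)Q+o(Q).$$
For small $r$, this contradicts Step 4. ∎

## 6. Proof of Theorem 4

**(a)** Put $\alpha=2/(q-1)$, so that $\alpha<N-2$. Choose a smooth nonincreasing function $\chi$ on $[0,\infty)$ with $\inf\chi>0$ and
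$$\chi(s)=\alpha\big(N-(\alpha+2)s\big)\qquad\text{for }0\le s\le1.$$
Define
$$f(x,t)=t^q\,\chi\big(|x|^2t^{q-1}\big).$$
This function is $C^1$, comparable to $t^q$, and nonincreasing in $|x|$.

We use the profiles $U_b=(b+|x|^2)^{-\alpha/2}$, $b>0$, which appear for autonomous equations in [LN] and [QS, §3]. Direct calculation gives
$$-\Delta U_b=\alpha U_b^q\Big(N-(\alpha+2)\frac{|x|^2}{b+|x|^2}\Big)=f(x,U_b).$$

Any solution $u\in H_0^1$ of (2) is classical. It is radial by the Gidas–Ni–Nirenberg theorem [GNN], which applies to $C^1$ nonlinearities nonincreasing in $|x|$. Uniqueness for the radial initial value problem gives $u=U_b$, where $b^{-\alpha/2}=u(0)$. But $U_b>0$ on $\partial\Omega$, a contradiction.

**(b)** We construct $f$ inductively, starting from $t^q$. Suppose that $f$ is locally Lipschitz, comparable to $t^q$, and equal to $t^q$ for $t\ge h$. We modify it on a compact subinterval of $(h+1,\infty)$ to create a solution with maximum above $h+1$. Constants implicit in $\asymp$ depend only on $N$ and $q$.

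Solve the radial equation inward from $u(1)=0$, $u'(1)=-m$, with $m>0$ small. The flux is
$$j(r)=-r^{N-1}u'(r)=m-\int_r^1\rho^{N-1}f(u)\,d\rho.$$
As long as $j>0$, we have $0\le u\le mr^{2-N}$. Fix $1<q_0<N/(N-2)$ and put $\nu=(N-2)q-N>0$. Since $f\le t^q+C_ht^{q_0}$,
$$0\le m-j(r)\le\frac{m^qr^{-\nu}}\nu+C_h'm^{q_0}.$$
Define $r_0$ by $m^{q-1}r_0^{-\nu}=\nu/4$. For small $m$, a continuation argument gives $m/2\le j\le m$ on $[r_0,1]$. As $m\to0$ we have $r_0\to0$, and $\tau=u(r_0)$ satisfies
$$\tau\asymp mr_0^{2-N},\qquad r_0^2\tau^{q-1}\asymp1,\qquad j(r_0)\asymp\tau^qr_0^N.$$
In particular, we may choose $m$ with $\tau>h+1$.

Choose a Lipschitz function $k\asymp1$ on $[0,1]$, constant near $0$, with
$$k(1)=1,\qquad\int_0^1k(s)s^{N-1}\,ds=\frac{j(r_0)}{\tau^qr_0^N}.$$
Extend $u$ to $B_{r_0}$ by solving $-\Delta u=\tau^qk(|x|/r_0)$ with boundary value $\tau$. The fluxes match, so $u$ is $C^2$ and strictly decreasing in $|x|$. Moreover, $u\asymp\tau$ on $B_{r_0}$.

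Redefine $f$ on $[\tau,u(0)]$ by
$$f(u(r))=\tau^qk(r/r_0).$$
On $[u(0),2u(0)]$, interpolate $f/t^q$ linearly back to $1$. The new $f$ is locally Lipschitz, satisfies $f\asymp t^q$ on the modified interval, and makes $u$ a solution of (2).

Repeat with $h=2u(0)$. Later modifications do not affect earlier solutions, and the comparison constants are the same at every step. The limiting $f$ has solutions with arbitrarily large maxima. ∎

## References

[AR] A. Ambrosetti, P. H. Rabinowitz, J. Funct. Anal. 14 (1973), 349–381.

[BT] H. Brezis, R. E. L. Turner, Comm. Partial Differential Equations 2 (1977), 601–614.

[CFM] A. M. Candela, G. Fragnelli, D. Mugnai, *Quasilinear problems without the Ambrosetti–Rabinowitz condition*, arXiv:1911.03910.

[CJ] M. Colin, L. Jeanjean, Nonlinear Anal. 56 (2004), 213–226.

[CM] D. G. Costa, C. A. Magalhães, Nonlinear Anal. 23 (1994), 1401–1412.

[CSS] A. M. Candela, A. Salvatore, C. Sportelli, *Bounded solutions for quasilinear modified Schrödinger equations*, arXiv:2208.11611.

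[D] E. DiBenedetto, Nonlinear Anal. 7 (1983), 827–850.

[DMS] M. Degiovanni, A. Musesti, M. Squassina, Calc. Var. Partial Differential Equations 18 (2003), 317–334.

[DP] L. Damascelli, R. Pardo, *A priori estimates for some elliptic equations involving the p-Laplacian*, arXiv:1709.05537.

[FLN] D. G. de Figueiredo, P.-L. Lions, R. D. Nussbaum, J. Math. Pures Appl. 61 (1982), 41–63.

[GNN] B. Gidas, W.-M. Ni, L. Nirenberg, Comm. Math. Phys. 68 (1979), 209–243.

[GS] B. Gidas, J. Spruck, Comm. Partial Differential Equations 6 (1981), 883–901.

[GV] M. Guedda, L. Véron, Nonlinear Anal. 13 (1989), 879–902.

[J] L. Jeanjean, Proc. Roy. Soc. Edinburgh Sect. A 129 (1999), 787–809.

[L] P.-L. Lions, SIAM Review 24 (1982), 441–467.

[LN] C.-S. Lin, W.-M. Ni, Proc. Amer. Math. Soc. 102 (1988), 271–277.

[LU] O. A. Ladyzhenskaya, N. N. Ural'tseva, *Linear and Quasilinear Elliptic Equations*, Academic Press, 1968.

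[LWW] J. Liu, Y. Wang, Z.-Q. Wang, J. Differential Equations 187 (2003), 473–493.

[MS] O. H. Miyagaki, M. A. S. Souto, J. Differential Equations 245 (2008), 3628–3638.

[QS] P. Quittner, Ph. Souplet, *Liouville theorems and universal estimates for superlinear elliptic problems without scale invariance*, arXiv:2407.04154.

[Se] J. Serrin, Acta Math. 111 (1964), 247–302.

[Si] B. Sirakov, *A new method of proving a priori bounds for superlinear elliptic PDE*, arXiv:1904.03245.

[St] M. Struwe, Acta Math. 160 (1988), 19–64.

[SZ] M. Schechter, W. Zou, Pacific J. Math. 214 (2004), 145–160.

[T] N. S. Trudinger, Comm. Pure Appl. Math. 20 (1967), 721–747.

[W] M. Willem, *Minimax Theorems*, Birkhäuser, 1996.
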